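\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Sharp uniqueness classes]{Sharp uniqueness classes for Schr\"odinger equations with time-dependent potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
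We find the exact power of growth at spatial infinity under which the Cauchy problem for $i\partial_tu+\Delta u=V(t,x)u$ has at most one solution, for bounded potentials that are H\"older continuous of order $s>0$ in $x$. In particular, in dimension $n\geq2$, bounded solutions are unique for all such real potentials if and only if $s>(n-1)/8$. As an application we obtain unconditional uniqueness of non-decaying solutions of nonlinear Schr\"odinger equations.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the uniqueness of solutions of the Cauchy problem for
\begin{equation}\label{eq:main}
\LL u=V(t,x)u,\qquad \LL:=i\partial_t+\Delta,\qquad x\in\R^n,
\end{equation}
when $V$ is bounded and $u$ is not assumed to have finite mass. Since the speed of propagation is infinite, some restriction on $u$ at spatial infinity is needed, and the problem is to find the right one. The same problem appears whenever two non-decaying solutions of a nonlinear Schr\"odinger equation are compared. The potential is then built from the solutions, so it depends on time and is no smoother than they are.

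Three related problems have definitive answers:
\begin{enumerate}[label=\textit{\roman*})]
\item For the heat equation, the bound $|u|\leq Ce^{C|x|^2}$ implies uniqueness and is essentially optimal, by the work of A.~Tychonoff \cite{Ty} and S.~T\"acklind \cite{Ta}. Bounded measurable coefficients do not affect this uniqueness class, see D.~Aronson \cite{Ar}.
\item For systems with constant coefficients, including the free Schr\"odinger equation, there is the theory of I.~M.~Gelfand and G.~E.~Shilov \cite{GS}.
\item For the Korteweg--de\,Vries equation, A.~Chapouto, R.~Killip and M.~Vi\c{s}an \cite{CKV} proved that all bounded solutions are determined by their data.
\end{enumerate}
Our contributions are the following.
\begin{itemize}
\item For the linear equation we determine, in every dimension and for every positive H\"older exponent of $V$, exactly which power bounds imply uniqueness. The end-point is included, and the counterexamples have real potentials.
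\item For nonlinear equations we prove uniqueness of bounded solutions with more than $(n-1)/8$ bounded derivatives, without using decay or integrability.
\end{itemize}
The weighted energy method, which settles the parabolic case, loses a derivative here. In its place we use
\begin{enumerate}
\item Kato smoothing and a frequency decomposition of the product $Vu$,
\item a nonlinear iteration on the exponent of growth,
\item for the counterexamples, focusing waves whose wave fronts are corrugated on many scales.
\end{enumerate}

\subsection{Earlier results on solutions without decay}
For $s>0$ let $C^s_*$ be the H\"older--Zygmund space $B^s_{\infty,\infty}(\R^n)$, which is the usual space of bounded H\"older functions when $s$ is not an integer. We put $\mathcal V^s:=L^\infty((0,1);C^s_*)$.

\begin{defn}
A function $u\in L^2_{\mathrm{loc}}([0,1]\times\R^n)$ is a \emph{null solution} of an equation if its extension by zero to $t<0$ solves the equation in the sense of distributions on $(-\infty,1)\times\R^n$. For $\gamma\geq0$ we write $u\in\mathcal G_\gamma$ if
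\[
\int_0^1\int_{|x|<R}|u(t,x)|^2\dd x\dd t\leq CR^\gamma\qquad\text{for all }R\geq1.
\]
\end{defn}
Bounded functions lie in $\mathcal G_n$, and $L^\infty_tL^p_x\subset\mathcal G_{n(1-2/p)}$ for $2\leq p\leq\infty$. The results closest to ours come from well-posedness theories, and are of three kinds.
\begin{enumerate}[label=\textit{\alph*})]
\item For smooth potentials, possibly unbounded, the Cauchy problem has been solved in modulation spaces by K.~Kato, M.~Kobayashi and S.~Ito \cite{KKI}, and in weighted Sobolev spaces of arbitrary negative order by W.~Ichinose and T.~Aoki \cite{IA}.
\item For potentials in the Sj\"ostrand class $M^{\infty,1}$, the propagator acts on modulation spaces that contain $L^\infty$. This is due to E.~Cordero, K.~Gr\"ochenig, F.~Nicola and L.~Rodino \cite{CGNR,CNR}.
\item Nonlinear equations with algebraic nonlinearities are locally well-posed in $M^{\infty,1}$, see \'A.~B\'enyi and K.~Okoudjou \cite{BO}. For the cubic equation on the line, global results have recently been obtained in \cite{Kl,KWXZ}.
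\end{enumerate}
The inclusion $C^s_*\subset M^{\infty,1}$ requires $s>n$, so on the H\"older scale \textit b) and \textit c) ask for more than $n$ derivatives. To our knowledge, the optimal uniqueness class for \eqref{eq:main} was not known for any $s$, nor for potentials with bounded derivatives of all orders.

\subsection{Summary of the results}
We allow a conjugate-linear term in the uniqueness theorem, with nonlinear equations in mind.

\begin{thm}\label{thm:unique}
Let $n\geq1$, $s>0$, and let $V,W\in\mathcal V^s$ be complex-valued. Suppose that $u\in\mathcal G_\gamma$ is a null solution of $\LL u=Vu+W\bar u$. If
\begin{equation}\label{eq:critical}
\gamma<1+8s,
\end{equation}
then $u=0$. For $n=1$ the same conclusion holds for every $\gamma$.
\end{thm}

In dimensions $n\geq2$, uniqueness fails already for $\gamma=1+8s$.

\begin{thm}\label{thm:sharp}
Let $n\geq2$ and $s>0$. There are $V,u\in C^\infty((-\infty,1]\times\R^n)$ which vanish for $t\leq0$ and satisfy \eqref{eq:main}, such that $V$ is real,
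\[
\|V(t)\|_{C^s_*}\leq Ct,\qquad |u(t,x)|\leq Ct\,\frac{\jap x^{4s-\frac{n-1}2}}{\log(2+|x|)}\qquad(0\leq t\leq1),
\]
and $u$ does not vanish identically on any strip $0<t<T$.
\end{thm}

If $4s-(n-1)/2\leq-n/p$, this solution belongs to $C([0,1];L^p)$. The two theorems therefore give the following.

\begin{cor}
Let $n\geq2$, $s>0$ and $2\leq p\leq\infty$. Solutions of \eqref{eq:main} in $L^\infty_tL^p_x$ are determined by their initial data, for every real $V\in\mathcal V^s$, if and only if
\[
s>\frac n4\Big(\frac12-\frac1p\Big)-\frac18 .
\]
For bounded solutions this reads $s>(n-1)/8$.
\end{cor}

When all derivatives of $V$ are bounded, Theorem \ref{thm:unique} covers every polynomial rate of growth. In contrast with \textit i) and \textit{ii}) above, nothing more can be allowed.

\begin{thm}\label{thm:smooth}
Let $n\geq2$, and let $\omega\colon[0,\infty)\to[1,\infty)$ be non-decreasing with $r^{-k}\omega(r)\to\infty$ as $r\to\infty$ for every $k$. Then there is a real potential, bounded together with all its derivatives in $t$ and $x$, for which \eqref{eq:main} has a smooth null solution $u\neq0$ with $|u(t,x)|\leq\omega(|x|)$.
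\end{thm}

Our application concerns unconditional uniqueness, in the sense of T.~Kato \cite{Ka}.

\begin{thm}\label{thm:NLS}
Let $n\geq1$, $s>(n-1)/8$, and let $\mathcal N\colon\mathbb C\to\mathbb C$ be smooth in the real sense. Two distributional solutions of $\LL u=\mathcal N(u)$ in $L^\infty((0,T);C^s_*)$ with the same initial data are equal.
\end{thm}

\begin{rem}\label{rem:zero}
For potentials that are merely bounded, uniqueness holds in $\mathcal G_\gamma$ when $\gamma<1$ \emph{(see Section \ref{sec:unique})}, and by \emph{Theorem \ref{thm:sharp}} it fails when $\gamma>1$ and $n\geq2$. We do not decide the case $\gamma=1$. Nor do we claim that the exponent in \emph{Theorem \ref{thm:NLS}} is optimal, since a nonlinear equation produces only special potentials.
\end{rem}

The following heuristic explains \eqref{eq:critical}. Put $g=(\gamma-1)/2$. A wave of frequency $N_j$ can converge from distance $N_j$ in unit time, and its amplitude is then $F_j|x|^{-(n-1)/2}$ for some constant $F_j$. When it reaches $|x|\approx N_{j-1}$, a potential of size $N_j^{-s}$ lets it emit a converging wave of the lower frequency $N_{j-1}$, with $F_{j-1}=N_j^{-s}F_j$. The growth condition demands that $F_j\leq N_{j-1}^g$. For $F_j=N_j^a$ these relations become
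\begin{equation}\label{eq:quadratic}
a^2-ga+gs\leq0,
\end{equation}
which has a positive solution exactly when $g\geq4s$. For $g=4s$ one finds $N_j=N_{j-1}^2$.

The proof of Theorem \ref{thm:unique} shows that a non-zero null solution would produce a solution of \eqref{eq:quadratic}. To realise the cascade we have to overcome two difficulties. First, each wave must stop converging at a prescribed radius without forming a strong caustic, since a fold would already violate the pointwise bound. We achieve this with a wave front modelled on Takagi's function, whose graph has little overlap with any thin tube (compare the sets studied by A.~Carbery \cite{Ca}). Second, a real potential conserves mass, so the emitting wave is depleted, and the depletion has to be controlled pointwise.

Several ideas in the construction are classical. Dispersive focusing is discussed by J.~Bona and J.-C.~Saut \cite{BS}. Passing a solution through infinitely many modes is the mechanism of the counterexamples to unique continuation of A.~Pli\'s \cite{Pl} and V.~Meshkov \cite{Me}. Resonant transfer by a real time-dependent potential was used by J.~Bourgain \cite{Bou} in the study of Sobolev norms, and our expansions are those of geometrical optics \cite{La}.

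Section \ref{sec:prelim} fixes the notation. Section \ref{sec:sharp} contains the proofs of Theorems \ref{thm:sharp} and \ref{thm:smooth}, and the later sections do not depend on it. Sections \ref{sec:linear} and \ref{sec:freq} provide the linear and bilinear estimates from which Theorem \ref{thm:unique} is deduced in Section \ref{sec:unique}. Theorem \ref{thm:NLS} is proved in Section \ref{sec:NLS}.

\section{Definitions and preliminaries}\label{sec:prelim}

We write $a\lesssim b$ for $a\leq Cb$, $a\approx b$ for $a\lesssim b\lesssim a$, and $\jap x=(1+|x|^2)^{1/2}$. The symbol $\nabla$ refers to $x$ only. Fix a real radial $\vartheta\in C_c^\infty(\R^n)$, equal to $1$ for $|\xi|\leq1$ and to $0$ for $|\xi|\geq2$. Put $P_1=\vartheta(D)$ and $P_M=\vartheta(D/M)-\vartheta(2D/M)$ for $M=2,4,8,\dots$, so that $\|V\|_{C^s_*}=\sup_MM^s\|P_MV\|_{L^\infty}$.

We need the smoothing inequality of \cite{CS,Sj,Ve} in the following form. If $\widehat\varphi$ is supported in $|\xi|\geq M/4$, then for all $r>0$
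\begin{equation}\label{eq:kato}
\|e^{it\Delta}\varphi\|_{L^2(\R\times\{|x|<r\})}\lesssim(r/M)^{1/2}\|\varphi\|_{L^2}.
\end{equation}

For a real function $\Theta$ one has
\begin{equation}\label{eq:wkb}
e^{-i\Theta}\LL(e^{i\Theta}a)=-(\partial_t\Theta+|\nabla\Theta|^2)a+i(\partial_ta+2\nabla\Theta\cdot\nabla a+a\Delta\Theta)+\Delta a.
\end{equation}
The functions and sets in the next definition depend on a large parameter $\lambda$. Constants may depend on the order of differentiation, but never on $\lambda$.

\begin{defn}
Let $Q\subset\R^{1+n}$ be compact.
\begin{enumerate}[label=\emph{(\roman*)}]
\item $S(Q)$ consists of the functions $a$ that are smooth near $Q$ and satisfy $|\partial_t^l\partial_x^\alpha a|\lesssim\lambda^l$ on $Q$ for all $l,\alpha$. The subclass $S_0(Q)$ consists of those that are smooth on $\R^{1+n}$ and supported in $Q$.
\item A real function $\Theta$, smooth near $Q$, is an \emph{admissible phase} on $Q$ if $\partial_t\Theta+|\nabla\Theta|^2=0$ near $Q$, and if $|\nabla\Theta|\lesssim\lambda$ and $|\partial^\alpha_x\Theta|\lesssim1$ on $Q$ for $|\alpha|\geq2$.
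\item A function is \emph{negligible} on a set if it and all its derivatives are $O(\lambda^{-K})$ there, for every $K$.
\end{enumerate}
\end{defn}

The class $S(Q)$ is an algebra, and $S_0(Q)$ is an ideal in it. If $a\in S(Q)$ and $|a|\gtrsim1$ on $Q$, then $1/a\in S(Q)$.

\begin{lem}\label{lem:time}
Let $\Theta$ be admissible on $Q$. Then $\lambda^{-1}\nabla\Theta$ and $\nabla^2\Theta$ have entries in $S(Q)$. If $|\partial_x^\alpha a|\lesssim1$ on $Q$ for all $\alpha$, and $\LL(e^{i\Theta}a)\in e^{i\Theta}S(Q)$, then $a\in S(Q)$.
\end{lem}
\begin{proof}
Use induction on the number of time derivatives. For the first assertion differentiate $\partial_t\nabla\Theta=-2(\nabla^2\Theta)\nabla\Theta$, and for the second solve \eqref{eq:wkb} for $\partial_ta$. Each time derivative brings in at most one factor $\nabla\Theta$.
\end{proof}

\section{On the sharpness of the growth conditions}\label{sec:sharp}

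In this section $n\geq2$, $x=(x_1,x')$, the parameter $\lambda$ is large, and
\[
\eta=1/\log\lambda,\qquad\Gamma=\exp\big((\log\lambda)^{7/10}\big).
\]

\subsection{A wave front without strong caustics}

\begin{lem}\label{lem:front}
There is a real $\phi\in C^\infty(\R)$ with $|\phi'|\leq\eta\lambda$ and $|\phi^{(l)}|\lesssim\eta$ for $l\geq2$, such that for all $t,y\in\R$
\begin{equation}\label{eq:count}
\#\{m\in\Z:\ |m|\leq\lambda,\ |m+2t\phi'(m)-y|\leq\jap t\}\leq\Gamma^{1/n}.
\end{equation}
\end{lem}
\begin{proof}
Let $k\geq2$ be the least integer with $4^{k^3}\geq\lambda$, let $b=4^{k^2}$, and put
\[
\psi_i(y)=\sum_{l=0}^i(3/b)^l\dist(b^ly,\Z),\qquad\psi=\psi_k.
\]
Then $0\leq\psi\leq1$, $|\psi'|\leq3^{k+1}$ and $|\psi-\psi_i|\leq(3/b)^{i+1}$ for $i<k$. We claim that for every affine function $L$ and every $d\geq b^{-k}$
\begin{equation}\label{eq:tube}
|\{y\in[-2,2]:|\psi(y)-L(y)|\leq d\}|\leq e^{Ck^2}d.
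\end{equation}
It suffices to take $d=b^{-k}$. Call the set $E$.

The function $\psi_i$ is affine on each interval of the grid $\frac12b^{-i}\Z$. Its slopes $\sum_{l\leq i}\pm3^l$ are integers with modulus strictly between $3^i/2$ and $3^{i+1}/2$. Hence, for all $i$ with at most one exception, every slope of $\psi_i$ differs from that of $L$ by at least $1/2$. For $i<k$ we have $|\psi_i-L|\leq2\cdot3^kb^{-i-1}$ on $E$. So if $i$ is not exceptional, the part of $E$ in an interval of the $i$-th grid has diameter at most $8\cdot3^kb^{-i-1}$, and meets at most $3^{k+3}$ intervals of the next grid. If $i$ is exceptional, it meets at most $b$ of them. Therefore $E$ meets at most $8b\,3^{k(k+3)}$ intervals of the $k$-th grid, which proves \eqref{eq:tube}.

Let $\eta'=3^{-k-1}\eta$ and $\tilde\psi(y)=\eta'\lambda\psi(y/\lambda)$, so that $|\tilde\psi'|\leq\eta$. Let $\phi'$ be the convolution of $\tilde\psi$ with a fixed smooth probability density supported in $[-1,1]$. The bounds on the derivatives follow, and $|\phi'-\tilde\psi|\leq\eta$.

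For $|t|\leq1$ the points $m+2t\phi'(m)$ are $1/2$-separated, and \eqref{eq:count} is clear. Let $|t|\geq1$. If $m$ is counted in \eqref{eq:count} and $|y'-m|\leq1/2$, then $|\tilde\psi(y')-(y-y')/(2t)|\leq2$. By \eqref{eq:tube} with $d=2/(\eta'\lambda)$, the number of such $m$ is at most $2e^{Ck^2}/\eta'\leq\exp(C'(\log\lambda)^{2/3})\leq\Gamma^{1/n}$.
\end{proof}

\subsection{Pulses}
Define
\[
\Phi^0(x)=\lambda x_1+\sum_{i=2}^n\phi(x_i),\qquad Y_t(x)=x+2t\nabla\Phi^0(x).
\]
For $|t|\leq1$ the map $Y_t$ is a diffeomorphism whose differential is $I+O(\eta)$. The formula $\Phi(t,Y_t(x))=\Phi^0(x)+t|\nabla\Phi^0(x)|^2$ defines a solution of $\partial_t\Phi+|\nabla\Phi|^2=0$ with $\nabla\Phi(t,Y_t(x))=\nabla\Phi^0(x)$. Consequently
\begin{equation}\label{eq:Phi}
\partial_{x_1}\Phi=\lambda,\qquad|\nabla_{x'}\Phi|\lesssim\eta\lambda,\qquad|\partial_x^\alpha\Phi|\lesssim\eta\quad(|\alpha|\geq2),
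\end{equation}
and $\Phi$ is admissible. Fix a smooth $\chi\colon\R\to[0,1]$, equal to $1$ on $[-\frac12,\frac12]$ and supported in $[-\frac23,\frac23]$, and set
\begin{gather*}
a^0(t,x)=\chi\Big(\frac{x_1-2\lambda t}{\lambda}\Big)\prod_{i\geq2}\chi\Big(\frac{x_i}\lambda\Big),\qquad
\zeta(t,x)=\chi\Big(\frac{x_1-2\lambda t}{3\lambda}\Big)\prod_{i\geq2}\chi\Big(\frac{x_i}{8\lambda\jap{\eta t}}\Big),\\
\Omega=\supp\zeta,\qquad Q_*=\{(t,x):|x|\leq\lambda/2,\ |x_1-2\lambda t|\leq\lambda/2\}.
\end{gather*}
All derivatives of $\zeta$ are bounded. On $Q_*$ we have $|t|\leq1/2$ and $a^0=1$, and $\zeta=1$ near $Q_*$. On $\Omega$,
\begin{equation}\label{eq:Omega}
|x_1-2\lambda t|\leq2\lambda,\qquad|x-2\lambda te_1|\leq6n\lambda(1+\eta|t|).
\end{equation}

\begin{lem}\label{lem:packets}
Let $|t'|\leq1$, and let $a(x)$ be supported in $|x-2\lambda t'e_1|_\infty\leq2\lambda/3$ with $|\partial^\alpha a|\lesssim1$ for all $\alpha$. Then $w(t)=e^{i(t-t')\Delta}(e^{i\Phi(t',\cdot)}a)$ has the following properties, uniformly in $t'$.
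\begin{enumerate}[label=\emph{(\roman*)}]
\item $|\partial_x^\alpha(e^{-i\Phi}w)|\lesssim1$ for $|t|\leq1$.
\item $|w|\lesssim\Gamma\jap t^{1-n/2}$ for all $t$.
\item $w$ is negligible on $\supp(1-\zeta)\cap\{|t|\leq\lambda^{3/4}\}$.
\end{enumerate}
\end{lem}
\begin{proof}
Take $\theta\in C_c^\infty([-1,1]^n)$ with $\sum_{m\in\Z^n}\theta(\cdot-m)=1$, and put $\xi_m=\nabla\Phi^0(m)$. By \eqref{eq:Phi},
\begin{equation}\label{eq:xi}
|\nabla\Phi(t,x)-\xi_m|\lesssim|x-Y_t(m)|\qquad(|t|\leq1).
\end{equation}
Hence
\[
\theta(Y_{t'}^{-1}(x)-m)\,e^{i\Phi(t',x)}a(x)=e^{i\xi_m\cdot x}\varphi_m(x-Y_{t'}(m)),
\]
where the $\varphi_m$ are supported in a fixed ball and have uniformly bounded derivatives. They vanish unless $|m|_\infty\leq\lambda$. By Galilean invariance,
\[
w(t,x)=\sum_{|m|_\infty\leq\lambda}e^{i\xi_m\cdot x-i(t-t')|\xi_m|^2}\,(e^{i(t-t')\Delta}\varphi_m)(x-Y_t(m)).
\]
The standard bound for Schwartz data gives
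\[
|\partial^\alpha e^{i(t-t')\Delta}\varphi_m(x)|\lesssim\jap t^{-n/2}\jap{x/\jap t}^{-K}\qquad\text{for all }\alpha,K.
\]
Now (i) follows from \eqref{eq:xi}, because the centres $Y_t(m)$ are $1/2$-separated for $|t|\leq1$. By \eqref{eq:count}, a cube of side $\jap t$ contains $O(\jap t\Gamma)$ centres, which gives (ii). On $\supp(1-\zeta)$ the distance to every centre is at least $\lambda/2$. Since there are $O(\lambda^n)$ centres and $|\xi_m|\lesssim\lambda$, this gives (iii).
\end{proof}

Our basic wave is the \emph{pulse} $G(t)=e^{it\Delta}(e^{i\Phi^0}a^0(0,\cdot))$.

\begin{lem}\label{lem:pulse}
The pulse has the following properties.
\begin{enumerate}[label=\emph{(\roman*)}]
\item $|G|\lesssim\Gamma\jap t^{-\frac{n-1}2}$, and $\LL(\zeta G)$ is negligible for $|t|\leq\lambda^{3/4}$.
\item $G\in e^{i\Phi}S(Q_*)$, and $|G|\geq1/2$ on $Q_*$.
\item Let $\Theta=\lambda x_1-\lambda^2t+|x'|^2/(4t)$, which solves $\partial_t\Theta+|\nabla\Theta|^2=0$. For $1\leq|t|\leq\lambda^{3/4}$ one has $|\nabla\Theta|\lesssim\lambda$ on $\Omega$, and
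\[
|\partial_x^\alpha(e^{-i\Theta}G)|\lesssim\Gamma|t|^{-\frac{n-1}2}(\lambda/|t|)^{|\alpha|}.
\]
\end{enumerate}
\end{lem}
\begin{proof}
We have $G=G_1(t,x_1)\prod_{i\geq2}G_2(t,x_i)$, where $G_1$ and $G_2$ are free solutions on the line with data $e^{i\lambda y}\chi(y/\lambda)$ and $e^{i\phi(y)}\chi(y/\lambda)$. By Fourier inversion, $|\partial_y^l(e^{-i\lambda y}G_1)|\lesssim\lambda^{-l}$. The proof of Lemma \ref{lem:packets}(ii), carried out in one variable, gives $|G_2|\lesssim\Gamma^{1/n}\jap t^{-1/2}$. Together with Lemma \ref{lem:packets}(iii), this proves (i).

By \eqref{eq:wkb} and \eqref{eq:Phi}, the function $e^{-i\Phi}\LL(e^{i\Phi}a^0)$ and all its $x$-derivatives are $O(\eta)$. Duhamel's formula and Lemma \ref{lem:packets}(i) give $e^{-i\Phi}G=a^0+O(\eta)$ for $|t|\leq1$. Thus (ii) follows from Lemmas \ref{lem:packets}(i) and \ref{lem:time}.

The explicit kernel of $e^{it\partial_y^2}$ shows that $e^{-iy^2/(4t)}G_2(t,y)$ has Fourier support in $|\xi|\leq\lambda/|t|$. Bernstein's inequality and \eqref{eq:Omega} now give (iii).
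\end{proof}

\subsection{Emission by a real potential}
We show next that a real potential acting on a pulse can imitate a given source of lower frequency. The function $z$ below accounts for the depletion of the pulse and for the non-resonant harmonics.

\begin{prop}\label{prop:emit}
Fix $0<\sigma\leq1/2$. Let $Q\subset Q_*$ be compact, let $\Psi$ be admissible on $Q$ with $|\nabla\Psi|\leq\lambda/2$, and let $0<\kappa\leq\lambda^{-1/2}$. Suppose that
\[
v\in\lambda^{-\sigma}e^{i\Psi}S(Q),\qquad f\in\kappa e^{i\Psi}S_0(Q).
\]
Then there are a smooth real $U$ supported in $Q$, and a smooth $z$ supported in $\Omega\cap\{t\geq-1/2\}$, such that for $|t|\leq\lambda^{3/4}$
\[
|\partial_t^l\partial_x^\alpha U|\lesssim\kappa\lambda^{2l+|\alpha|},\qquad|z|\lesssim\lambda^{-1/10}\jap t^{-\frac{n-1}2},
\]
and $f+\LL z-U(\zeta G+v+z)$ is negligible. The constants depend only on $n$, $\sigma$ and the constants in the hypotheses.
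\end{prop}
\begin{proof}
For $k\in\Z$ let $\Phi_k=k\Phi+(1-k)\Psi$. Let $\A$ and $\A_0$ be the classes of sums $\sum_ke^{i\Phi_k}a_k$, over a bounded range of $k$, with $a_k$ in $S(Q)$ and in $S_0(Q)$ respectively. Since $\partial_t\Phi_k+|\nabla\Phi_k|^2=(k^2-k)|\nabla(\Phi-\Psi)|^2$, formula \eqref{eq:wkb} gives
\begin{equation}\label{eq:ladder}
e^{-i\Phi_k}\LL(e^{i\Phi_k}a)-(k-k^2)|\nabla(\Phi-\Psi)|^2a\in\lambda S_0(Q)\qquad\text{for }a\in S_0(Q).
\end{equation}
Moreover $|\nabla(\Phi-\Psi)|\geq\lambda/2$, so $|\nabla(\Phi-\Psi)|^{-2}\in\lambda^{-2}S(Q)$.

\medskip\noindent\textbf{The linear step.}
Let $E=\sum e^{i\Phi_k}a_k\in\A_0$, and put $U'=2\re(e^{i\Psi}a_0/G)$. By Lemma \ref{lem:pulse}(ii),
\begin{equation}\label{eq:U}
U'\in e^{i(\Phi-\Psi)}S_0(Q)+e^{-i(\Phi-\Psi)}S_0(Q).
\end{equation}
In particular, multiplication by $U'$ maps $\A$ into $\A_0$. Also $U'G-e^{i\Psi}a_0\in e^{i\Phi_2}S_0(Q)$, so $E-U'G=\sum_{k\neq0}e^{i\Phi_k}a_k'$ with $a_k'\in S_0(Q)$. Put
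\[
z'=i\int_{-1}^te^{i(t-t')\Delta}(e^{i\Phi}a_1')(t')\dd t'+\sum_{k\neq0,1}\frac{e^{i\Phi_k}a'_k}{(k^2-k)|\nabla(\Phi-\Psi)|^2}.
\]
The operator $\LL$ maps the first term to $-e^{i\Phi}a_1'$, so \eqref{eq:ladder} gives
\begin{equation}\label{eq:gain}
E+\LL z'-U'G\in\lambda^{-1}\A_0.
\end{equation}
By Lemmas \ref{lem:packets} and \ref{lem:time}, $z'$ belongs to $\A$ and satisfies (ii) and (iii) of Lemma \ref{lem:packets}. It vanishes for $t\leq-1/2$, and $\LL z'$ is supported in $Q$.

\medskip\noindent\textbf{The iteration.}
Start from $U_0=z_0=0$ and write $E_m=f+\LL z_m-U_m(G+v+z_m)$. We claim that $E_m\in\kappa\lambda^{-m\sigma}\A_0$, which is true for $m=0$. Given this for $m$, apply the linear step to $E_m$ to obtain $U'_m$ and $z'_m$, whose bounds carry the factor $\kappa\lambda^{-m\sigma}$. Put $U_{m+1}=U_m+U_m'$ and $z_{m+1}=z_m+z'_m$. Then
\[
E_{m+1}=(E_m+\LL z_m'-U_m'G)-U'_m(v+z_m)-U_{m+1}z_m'.
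\]
Here $v+z_m\in\lambda^{-\sigma}\A$, and $U_{m+1}$ is $\kappa$ times a function of the form \eqref{eq:U}. Since $\kappa\leq\lambda^{-\sigma}$, the claim for $m+1$ follows from \eqref{eq:gain}.

We stop at $m=m(\lambda)$, where $m(\lambda)\to\infty$ so slowly that every constant involving at most $m(\lambda)$ steps, derivatives and orders of decay is below $\lambda^{\sigma/2}$. The corrections after the first are then summable geometrically, so $U_m$ and $z_m$ obey the same bounds as $U_0'$ and $z_0'$. Moreover $E_m$ is negligible, because a derivative of an element of $\A_0$ costs at most $\lambda^2$. Take $U=U_m$ and $z=\zeta z_m$. Since $\zeta=1$ near $Q$, the cut-off adds only the negligible error $[\LL,\zeta]z_m$. Finally,
\[
|z|\lesssim\kappa\Gamma\jap t^{1/2}\jap t^{-\frac{n-1}2}\lesssim\lambda^{-1/8}\Gamma\jap t^{-\frac{n-1}2}\qquad(|t|\leq\lambda^{3/4}).\qedhere
\]
\end{proof}

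\subsection{The cascade}
Let $\delta=1/(200n)$ and define
\begin{gather*}
N_j=\exp\big(2^j-(9/5)^j\big),\qquad\tau_j=2^{-j},\qquad I_j=[(1-\delta)\tau_j,(1+\delta)\tau_j],\\
R_j=8\delta N_{j-1}\tau_{j-1},\quad\lambda_j=(N_jR_j)^{1/2},\quad h_j=(R_j/N_j)^{1/2},\quad J_j=\lfloor\delta\tau_j/(8h_j^2)\rfloor.
\end{gather*}
Let $\eta_j$ and $\Gamma_j$ correspond to $\lambda=\lambda_j$. Note that $\lambda_jh_j=R_j$ and $\lambda_j/h_j=N_j$. Each of $N_{j-1}$, $R_j$, $h_j^{-2}$ and $J_j$ equals $N_j^{1/2+o(1)}$, while $\lambda_j=N_j^{3/4+o(1)}$. Hence, for large $j$,
\begin{equation}\label{eq:params}
h_j^{-2}\leq\lambda_j^{3/4},\qquad J_j\geq\lambda_j^{1/2},\qquad h_jN_{j-2}\leq1,\qquad\log\Gamma_j=o((5/3)^j).
\end{equation}
The third relation holds because $h_j^2N_{j-2}^2\leq N_{j-1}N_{j-2}^2/N_j=\exp(-\frac{14}{25}(9/5)^{j-2})$, and the fourth because $2^{7/10}<5/3$.

Let $\nu_j=e_1$ for even $j$ and $\nu_j=e_2$ for odd $j$, and put
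\[
c_j=-\sum_{0\leq i<j}N_i\tau_i\nu_i=-25nR_j\nu_{j-1}+o(R_j).
\]
The $j$-th wave will be a train of $J_j$ pulses of frequency $N_j$ and size $R_j$, moving in the direction $\nu_j$. It is emitted near $c_{j+1}$ during $I_{j+1}$, and it comes to a focus near $c_j$ during $I_j$.

\begin{prop}\label{prop:cascade}
Let $0<\sigma\leq1/2$. There is a sequence $k_j\to\infty$, depending only on $n$ and $\sigma$, with the following property. Suppose that for all large $j$
\[
1\leq F_j\leq N_j^{k_j},\qquad\eps_j:=\Gamma_jF_{j-1}/F_j\leq N_j^{-\sigma}.
\]
Then, for every sufficiently large $j_0$, there are smooth functions $V=\sum_{j>j_0}V_j$ and $u$ on $(-\infty,1]\times\R^n$ with $\LL u=Vu$, such that
\begin{enumerate}[label=\emph{(\roman*)}]
\item $V_j$ is real, is supported in $I_j\times\R^n$, and $|\partial_t^l\partial_x^\alpha V_j|\lesssim2^j\eps_jN_j^{2l+|\alpha|}$;
\item $\displaystyle|u(t,x)|\lesssim\sum_{j\geq j_0,\ \tau_j\leq4t}\Big(\Gamma_jF_j|x|^{-\frac{n-1}2}\mathbf 1_{\{R_j\leq|x|\leq CN_j\}}+N_j^{-1}\jap x^{-n}\Big)$;
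\item $u(\tau_j,c_j)\neq0$ for all large $j$.
\end{enumerate}
\end{prop}
\begin{proof}
We work in $0\leq t\leq1$, and all indices $j$ are large. No constant below depends on $j_0$ or on the sequence $(F_j)$.

\medskip\noindent\textbf{Step I. The trains of pulses.}
For $0\leq\ell<J_j$ let $t_{j,\ell}=\tau_j+4\ell h_j^2\in[\tau_j,(1+\delta/2)\tau_j]$. Choose an orthogonal $O_j$ with $O_j\nu_j=e_1$. We call
\[
(\tilde t,\tilde x)=\big(h_j^{-2}(t-t_{j,\ell}),\ h_j^{-1}O_j(x-c_j)\big)
\]
the $(j,\ell)$-coordinates. In them $\LL$ becomes $h_j^{-2}\LL$, and $|\tilde t|\leq\lambda_j^{3/4}$ by \eqref{eq:params}. Let $G_{j,\ell}$, $\zeta_{j,\ell}$, $\Theta_{j,\ell}$ and $\Omega_{j,\ell}$ be the objects which in these coordinates are $G$, $\zeta$, $\Theta$ and $\Omega$ with $\lambda=\lambda_j$. Put
\[
A_j=F_jR_j^{-\frac{n-1}2},\qquad v_j=A_j\sum_\ell\zeta_{j,\ell}G_{j,\ell},\qquad\rho_j=\frac{t-\tau_j}{h_j^2}-\frac{(x-c_j)\cdot\nu_j}{2R_j}.
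\]
Then $\rho_j-4\ell=\tilde t-\tilde x_1/(2\lambda_j)$. By \eqref{eq:Omega} we have $|\rho_j-4\ell|\leq1$ on $\Omega_{j,\ell}$, so for fixed $j$ these sets are disjoint. On $\Omega_{j,\ell}$ we also have
\begin{equation}\label{eq:tubej}
|x-c_j-2N_j(t-t_{j,\ell})\nu_j|\leq6n(R_j+\eta_jN_j|t-t_{j,\ell}|).
\end{equation}
Since $\nu_j\perp\nu_{j-1}$, it follows that on $\Omega_{j,\ell}$
\begin{equation}\label{eq:size}
R_j\leq|x|\lesssim N_j,\qquad|x|\approx R_j+N_j|t-t_{j,\ell}|\approx R_j\jap{\tilde t\,}.
\end{equation}
If $t\in I_j$, then $|t-t_{j-1,\ell'}+\tau_{j-1}/2|\leq\delta\tau_{j-1}$. Applying \eqref{eq:tubej} with $j-1$ in place of $j$, we obtain
\begin{equation}\label{eq:ball}
|x-c_j|\leq R_j/4+o(R_j)\leq R_j/2\qquad\text{on }\Omega_{j-1,\ell'}\cap\{t\in I_j\}.
\end{equation}

\medskip\noindent\textbf{Step II. Switching on a train.}
Let $\beta\colon\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,-\frac14]$ and to $1$ on $[\frac14,\infty)$. Put
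\[
\beta_j=J_j^{-1}\sum_{0\leq\ell<J_j}\beta(\rho_j-4\ell).
\]
On $\Omega_{j-1,\ell'}$ we have $|h_j^2\rho_j-(t-\tau_j)|\lesssim N_{j-1}/N_j=o(\tau_j)$. Hence $\beta_jv_{j-1}$ vanishes before $I_j$ and equals $v_{j-1}$ after $I_j$. Furthermore
\[
\LL(\beta_jv_{j-1})=\beta_j\LL v_{j-1}+\sum_\ell f_{j,\ell},\qquad f_{j,\ell}=J_j^{-1}[\LL,\beta(\rho_j-4\ell)]v_{j-1}.
\]
The function $f_{j,\ell}$ is supported in the compact set
\[
Q_{j,\ell}=\{|\rho_j-4\ell|\leq1/4\}\cap\bigcup_{\ell'}\Omega_{j-1,\ell'}\subset I_j\times\R^n.
\]

We check the hypotheses of Proposition \ref{prop:emit} in the $(j,\ell)$-coordinates, with $\lambda=\lambda_j$. By \eqref{eq:ball}, $Q_{j,\ell}$ becomes a subset $Q$ of $Q_*$. Near the part of $Q$ that lies in $\Omega_{j-1,\ell'}$ put $\Psi=\Theta_{j-1,\ell'}$. On that part $|t-t_{j-1,\ell'}|\approx\tau_j$, so the time variable of the $(j-1,\ell')$-coordinates has size $\tau_jh_{j-1}^{-2}\approx R_j/R_{j-1}$, and Lemma \ref{lem:pulse}(iii) applies. In the $(j,\ell)$-coordinates the gradient of $\Psi$ is $O(N_{j-1}h_j)=o(\lambda_j)$, its Hessian is $O(h_j^2/\tau_j)$, and its higher spatial derivatives vanish. So $\Psi$ is admissible and $|\nabla\Psi|\leq\lambda_j/2$. The same lemma gives
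\[
|\partial_{\tilde x}^\alpha(e^{-i\Psi}A_{j-1}G_{j-1,\ell'})|\lesssim A_{j-1}\Gamma_{j-1}\Big(\frac{R_{j-1}}{R_j}\Big)^{\frac{n-1}2}\Big(\frac{h_jR_{j-1}}{\tau_j}\Big)^{|\alpha|}\lesssim\eps_jA_j,
\]
because $h_jR_{j-1}/\tau_j\lesssim h_jN_{j-2}\leq1$. The functions $\zeta_{j-1,\ell'}$ and $\beta_j$ have bounded derivatives in the $(j,\ell)$-coordinates. By Lemma \ref{lem:time}, both $v_{j-1}/A_j$ and $v:=\beta_jv_{j-1}/A_j$ therefore lie in $\eps_je^{i\Psi}S(Q)$. It follows that
\[
f:=\frac{h_j^2f_{j,\ell}}{A_j}=\frac1{J_j}\Big(i\beta'-\frac{\beta'}{\lambda_j}\partial_{\tilde x_1}+\frac{\beta''}{4\lambda_j^2}\Big)\frac{v_{j-1}}{A_j}\in\frac{\eps_j}{J_j}e^{i\Psi}S_0(Q),
\]
where $\beta'$ and $\beta''$ are evaluated at $\rho_j-4\ell$.

Since $\eps_j\leq\lambda_j^{-\sigma}$ and $J_j\geq\lambda_j^{1/2}$, Proposition \ref{prop:emit} applies with $\kappa=\eps_j/J_j$. Let $U_{j,\ell}$ and $z_{j,\ell}$ be the resulting functions, written in the variables $(t,x)$. Define
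\[
V_j=h_j^{-2}\sum_\ell U_{j,\ell}\quad(j>j_0),\qquad u_j=\beta_{j+1}v_j+A_j\sum_\ell z_{j,\ell}\quad(j\geq j_0),
\]
where we set $z_{j_0,\ell}=0$. As $J_jh_j^2\approx2^{-j}$, property (i) holds. The function $u_j$ is supported in $\bigcup_\ell\Omega_{j,\ell}$ and vanishes before $I_{j+1}$. By Lemma \ref{lem:pulse}(i) and \eqref{eq:size},
\begin{equation}\label{eq:uj}
|u_j|\lesssim\Gamma_jF_j|x|^{-\frac{n-1}2}\mathbf 1_{\{R_j\leq|x|\leq CN_j\}}.
\end{equation}
Both $u_j$ and $V_j$ are supported in $|x|\geq R_j$. Hence the sums $\sum u_j$ and $V=\sum V_j$ are locally finite, and their extensions by zero to $t\leq0$ are smooth.

\medskip\noindent\textbf{Step III. The error.}
Suppose that $t\in I_j$ and $|x-c_j|\leq R_j/2$. Then $u_i=0$ for $i>j$ by \eqref{eq:uj}, and $u_i=0$ for $i\leq j-2$ because these trains have not yet been switched on. Also $u_{j-1}=\beta_jv_{j-1}$, since the $z_{j-1,\ell'}$ vanish before $I_{j-1}$, and $\beta_{j+1}v_j=v_j$. Thus on $Q_{j,\ell}$
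\[
\sum_iu_i=A_j(\zeta_{j,\ell}G_{j,\ell}+z_{j,\ell})+\beta_jv_{j-1}.
\]
Consequently $(\LL-V)\sum_{j\geq j_0}u_j=\sum_{j\geq j_0}E_j$, where $E_{j_0}=\beta_{j_0+1}\LL v_{j_0}$ and, for $j>j_0$,
\[
E_j=\beta_{j+1}\LL v_j+\sum_\ell\Big(f_{j,\ell}+A_j\LL z_{j,\ell}-h_j^{-2}U_{j,\ell}\big(A_j\zeta_{j,\ell}G_{j,\ell}+\beta_jv_{j-1}+A_jz_{j,\ell}\big)\Big).
\]
By Lemma \ref{lem:pulse}(i) and Proposition \ref{prop:emit}, $E_j$ and all its derivatives are $O(F_jN_j^{-K})$ for every $K$. Moreover $E_j$ is supported in $|x|\lesssim N_j$ and vanishes before $I_{j+1}$.

\medskip\noindent\textbf{Step IV. Removal of the error.}
From the beginning of $I_{j+1}$ onwards, $V=\sum_{i\leq j+1}V_i$ is real, smooth and compactly supported, and each of its derivatives is bounded by a power of $N_j$. Let $r_j$ be the Schwartz class solution of $(\LL-V)r_j=-E_j$ that vanishes before $I_{j+1}$. Since $V$ is real, the propagator is unitary, so for all multi-indices $\alpha,\alpha'$
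\[
\sup_t\|x^{\alpha'}\partial_x^\alpha r_j\|_{L^2}\leq\sup_t\|x^{\alpha'}\partial_x^\alpha E_j\|_{L^2}+\sup_t\|[\LL-V,x^{\alpha'}\partial_x^\alpha]r_j\|_{L^2}.
\]
Each term of the commutator has either a smaller $|\alpha'|$, or the same $\alpha'$ and a smaller $|\alpha|$, and its coefficient is bounded by a power of $N_j$. By induction on $|\alpha'|$ and then on $|\alpha|$, all these norms are $O(F_jN_j^{-K})$ for every $K$. Sobolev embedding and the equation now give
\[
\jap x^K|\partial_t^l\partial_x^\alpha r_j|\leq C_KF_jN_j^{-3K}\qquad(l+|\alpha|\leq K),
\]
where $C_K$ depends only on $K$, $n$ and $\sigma$. Let $k_j$ be the largest $K\leq j$ with $C_K\leq N_j$. Then $k_j\to\infty$, and for $K=k_j$ and $F_j\leq N_j^{k_j}$ the right-hand side is at most $N_j^{-k_j}$. Hence $u=\sum_{j\geq j_0}(u_j+r_j)$ is a smooth solution of $\LL u=Vu$, and (ii) follows from \eqref{eq:uj}.

At the point $(\tau_j,c_j)$ we have $|\zeta_{j,0}G_{j,0}|=1$, $z_{j,0}=o(1)$ and $|u_{j-1}|\lesssim\eps_jA_j$. Therefore $|\sum_iu_i|\geq A_j/2\geq N_j^{-n}$ there. At time $\tau_j$ the $r_i$ with $i\leq j-2$ vanish, and the remaining ones sum to $O(N_j^{-K})$ for every $K$. This proves (iii).
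\end{proof}

\subsection{Proofs of Theorems \ref{thm:sharp} and \ref{thm:smooth}}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Take $\sigma=\min(s,1/2)$ and $F_j=N_{j-1}^{4s}\exp(-(5/3)^j)$. Since
\[
\log N_j-4\log N_{j-1}+4\log N_{j-2}=-\tfrac1{25}(9/5)^{j-2},
\]
we have
\[
\log(\eps_jN_j^s)\leq\log\Gamma_j+(5/3)^j-\tfrac s{25}(9/5)^{j-2}.
\]
Together with the last relation in \eqref{eq:params}, this shows that for large $j$
\[
\eps_j\leq4^{-j}N_j^{-s},\qquad\Gamma_jF_j\leq8^{-j}R_j^{4s}.
\]
So Proposition \ref{prop:cascade} applies. By (i), $\|P_MV_j(t)\|_{L^\infty}\lesssim2^{-j}N_j^{-s}\min(1,(N_j/M)^K)$ for every $K$. The intervals $I_j$ are disjoint, so $\|V(t)\|_{C^s_*}\lesssim t$.

In the $j$-th term of (ii) we have $2^{-j}\lesssim t$, and $\log(2+|x|)\lesssim2^j$ when $|x|\lesssim N_j$. That term is therefore at most a constant times $2^{-j}t\jap x^{4s-\frac{n-1}2}/\log(2+|x|)$. We sum in $j$. By (iii), $u$ vanishes on no strip $0<t<T$.
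\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
Take $\sigma=1/3$ and $F_j=N_j^{m_j}$. Here $m_j\geq1$ is non-decreasing and tends to infinity so slowly that $m_j\leq k_j$ and $2^j\Gamma_jF_j\leq\omega(R_j)$ for large $j$. This is possible because $2^j\Gamma_j\leq N_j\leq R_j^3$. Then $\eps_j\leq\Gamma_j(N_{j-1}/N_j)^{m_j}\leq N_j^{-m_j/3}$ for large $j$. By Proposition \ref{prop:cascade}, all derivatives of $V$ are bounded, $u\neq0$ and $|u|\lesssim\omega(|x|)$. It remains to multiply $u$ by a small constant.
\end{proof}

\section{Basic weighted estimates for the Duhamel integral}\label{sec:linear}

From now on $n\geq1$, and $M,N,R\geq1$ are powers of $2$. Fix $0<T\leq1$ and a positive integer $K$, and put
\[
\|f\|_R=R^{-1/2}\big\|\jap{x/R}^{-K}f\big\|_{L^2((0,T)\times\R^n)}.
\]
The constants in this section and the next do not depend on $T$.

\begin{lem}\label{lem:mult}
If $|\partial^\alpha m|\lesssim R^{|\alpha|}$ for $|\alpha|\leq K$, then $m(D)$ is bounded on $L^2(\jap{x/R}^{-2K}\dd x)$, uniformly in $R$.
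\end{lem}
\begin{proof}
By Plancherel's theorem, the norm of $L^2(\jap{x/R}^{2K}\dd x)$ is equivalent to $\sum_{|\alpha|\leq K}R^{-|\alpha|}\|\partial^\alpha\widehat f\|_{L^2}$. Leibniz's rule shows that $\bar m(D)$ is bounded in this norm, and the lemma follows by duality.
\end{proof}

For every $R$, the lemma applies uniformly to $P_M$, to $M^{-1}\nabla\vartheta(D/2M)$, and to $e^{it\Delta}\vartheta(D/2R)$ with $|t|\leq1$. Fix a real Schwartz function $\mu$ such that $\mu\geq1$ on the unit ball and $\widehat\mu$ is supported in $|\xi|\leq1/4$, and write $\mu_R=\mu(\cdot/R)$.

\begin{lem}\label{lem:duhamel}
Let $u$ be a null solution of $\LL u=f$ with $\|u\|_1+\|f\|_1<\infty$. Then
\[
\|P_Mu\|_R\lesssim T^{1/2}\|P_Mf\|_{\max(M,R)}.
\]
\end{lem}
\begin{proof}
Put $v=P_Mu$. By Lemma \ref{lem:mult}, $\Delta$ is a bounded operator on the closed subspace of $L^2(\jap x^{-2K}\dd x)$ with Fourier support in $|\xi|\leq2M$. So $\LL v=P_Mf$ is an ordinary differential equation in that space, and
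\[
v(t)=-i\int_0^te^{i(t-t')\Delta}P_Mf(t')\dd t'.
\]
If $M\leq R$, we may insert $\vartheta(D/2R)$ under the integral, and Lemma \ref{lem:mult} gives $\|v\|_R\lesssim T\|P_Mf\|_R$.

Let $M>R$. The function $\mu_Mv$ has Fourier support in $|\xi|\geq M/4$, and
\[
H:=\LL(\mu_Mv)=\mu_MP_Mf+2\nabla\mu_M\cdot\nabla v+(\Delta\mu_M)v.
\]
By Lemma \ref{lem:mult} and the case already proved,
\[
\|H\|_{L^2((0,T)\times\R^n)}\lesssim M^{1/2}(\|P_Mf\|_M+\|v\|_M)\lesssim M^{1/2}\|P_Mf\|_M.
\]
Duhamel's formula, Minkowski's inequality and \eqref{eq:kato} give, for $r\leq M$,
\[
\|v\|_{L^2((0,T)\times\{|x|<r\})}\lesssim(r/M)^{1/2}\|H\|_{L^1_tL^2_x}\lesssim r^{1/2}T^{1/2}\|P_Mf\|_M.
\]
We multiply by $R^{-1/2}(R/r)^K$ and sum over dyadic $r\in[R,M]$. This controls the contribution of $|x|<M$ to $\|v\|_R$. For $|x|\geq M$ we have $R^{-1/2}\jap{x/R}^{-K}\lesssim M^{-1/2}\jap{x/M}^{-K}$, so the remaining contribution is $O(\|v\|_M)$.
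\end{proof}

\section{Frequency decomposition of the potential term}\label{sec:freq}

As in J.-M.~Bony's decomposition of a product \cite{Bo}, we distinguish whether the frequencies of $u$ and of the product are comparable or one of them dominates. In the second case the potential must supply the larger frequency.

\begin{lem}\label{lem:product}
Let $s>0$, $V,W\in\mathcal V^s$, $\|u\|_1<\infty$ and $f=Vu+W\bar u$. Then
\[
\|P_Nf\|_R\lesssim\sum_Mc(M,N)\|P_Mu\|_R,
\]
where $c(M,N)=1$ if $N/8\leq M\leq8N$, and $c(M,N)=\max(M,N)^{-s}$ otherwise. Moreover $\sup_N\sum_Mc(M,N)<\infty$.
\end{lem}
\begin{proof}
The series $u=\sum P_Mu$ converges in the norm $\|\cdot\|_R$. The terms with $N/8\leq M\leq8N$ are estimated by Lemma \ref{lem:mult} and the boundedness of $V$. For the other terms put $B=\max(M,N)$. The supports of the symbols of $P_M$ and $P_N$ are at distance at least $3B/8$, whereas $\vartheta(8D/B)V$ has Fourier support in $|\xi|\leq B/4$. So in $P_N(VP_Mu)$ we may replace $V$ by $V-\vartheta(8D/B)V$, which is $O(B^{-s})$. The term $W\bar u$ is treated in the same way, since $P_M\bar u=\overline{P_Mu}$. The last assertion holds because $s>0$.
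\end{proof}

\section{Uniqueness of solutions}\label{sec:unique}

We now prove Theorem \ref{thm:unique}. It suffices to show that $u$ vanishes on some strip $0<t<T$, for this can then be applied with the origin of time placed at the last moment up to which $u$ vanishes. Increasing $\gamma$ if necessary, we assume that $g=(\gamma-1)/2>s$, and we fix $K>\gamma/2$. Put
\[
f=Vu+W\bar u,\qquad X(R)=\max_{N\leq R}\|P_Nf\|_R.
\]
Since $u\in\mathcal G_\gamma$, we have $\|u\|_R\lesssim R^g$. Hence there is a constant $C_u$ such that $\|P_Mu\|_R\leq C_uR^g$ and $X(R)\leq C_uR^g$ for all $M$ and $R$. On the other hand, Lemma \ref{lem:duhamel} gives
\begin{equation}\label{eq:PM}
\|P_Mu\|_R\lesssim T^{1/2}X(\max(M,R)).
\end{equation}
We insert both bounds for $\|P_Mu\|_R$ into Lemma \ref{lem:product}, and obtain
\begin{equation}\label{eq:key}
\begin{gathered}
X(R)\leq C_0T^{1/2}\max_{R\leq M\leq8R}X(M)+C_0\,Z(R),\\
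Z(R):=\sum_{M>8R}M^{-s}\min\big(T^{1/2}X(M),\,C_uR^g\big),
\end{gathered}
\end{equation}
with $C_0$ independent of $u$ and $T$. Choose $T$ so that $C_0T^{1/2}(8^g+\sum_MM^{-s})\leq1/2$. We claim that for $0\leq b\leq g$
\begin{equation}\label{eq:absorb}
Z(R)\lesssim R^b\quad\text{implies}\quad X(R)\lesssim R^b.
\end{equation}
Indeed, $k$ iterations of \eqref{eq:key} give $X(R)\lesssim\sum_{i<k}2^{-i}R^b+2^{-k}R^g$, and we let $k\to\infty$.

Suppose that $X(R)\lesssim R^a$ for some $a>s$. Splitting the sum at $M=R^{g/a}$, we find $Z(R)\lesssim\sum_MM^{-s}\min(M^a,R^g)\lesssim R^{g(1-s/a)}$. Therefore, for $a>s$,
\begin{equation}\label{eq:moebius}
X(R)\lesssim R^a\quad\text{implies}\quad X(R)\lesssim R^{g(1-s/a)}.
\end{equation}

\subsection{The case $\gamma<1+8s$}
Here $g<4s$. Let $a_*\leq g$ be the infimum of the exponents $a$ for which $X(R)\lesssim R^a$. If $a_*\geq s$, then letting $a\downarrow a_*$ in \eqref{eq:moebius} gives $a_*\leq g(1-s/a_*)$. This says that $a_*$ solves \eqref{eq:quadratic}, which is impossible because $g^2-4gs<0$.

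Thus $a_*<s$. It follows that $Z$ is bounded, and by \eqref{eq:absorb} so is $X$. Now \eqref{eq:key} and the choice of $T$ give $\sup X\leq\frac12\sup X$. Hence $X=0$, and \eqref{eq:PM} shows that $u=0$ for $0<t<T$.

\subsection{The case $n=1$}
On the line an incoming wave cannot miss the origin, and we use this to lower $g$. Suppose that $g\geq4s$. By \eqref{eq:moebius} with $a=g$ and by \eqref{eq:PM}, for dyadic $B\geq R$ we have
\begin{equation}\label{eq:low}
\sum_{M\leq B}\|P_Mu\|_R\lesssim B^{g-s}\log(2B).
\end{equation}

For $M>B$ split $P_M=P_M^++P_M^-$ according to the sign of the frequency. The function $v=P_M^\pm u$ satisfies
\[
\partial_t|v|^2+2\partial_x\im(\bar v\,\partial_xv)=2\im(\bar v\,P_M^\pm f).
\]
Let $q(x)=\int_{-\infty}^x(R^{-1}\mu_R^2-\mu^2)\dd y$. The integrand has mean zero, so $|q(x)|\lesssim\jap{x/R}^{-2K}$. We multiply the identity by $(T-t)q(x)$ and integrate, which gives
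\[
\Big|\int_0^T(T-t)\int_\R(R^{-1}\mu_R^2-\mu^2)\im(\bar v\,\partial_xv)\dd x\dd t\Big|\lesssim R\big(\|v\|_R^2+\|P_M^\pm f\|_R^2\big)\lesssim R^{1+2g}.
\]
Since $\mu_Rv$ has Fourier support in $\pm[M/4,3M]$,
\[
\pm\int\mu_R^2\im(\bar v\,\partial_xv)\dd x=\pm\im\int\overline{\mu_Rv}\,\partial_x(\mu_Rv)\dd x\approx M\|\mu_Rv\|_{L^2}^2,
\]
and the same holds with $\mu$ in place of $\mu_R$. Therefore
\[
R^{-1}\|\mu_RP_M^\pm u\|^2_{L^2((0,T/2)\times\R)}\lesssim\|P_M^\pm u\|_1^2+R^{1+2g}/M,
\]
where the constant may now depend on $T$. The Fourier supports of the functions $\mu_RP^\pm_Mu$ have bounded overlap. Also $\sum_{M>B}\|P_M^\pm u\|_1^2\lesssim\|u\|_1^2$, as one sees by applying Lemma \ref{lem:mult} to finite sums of the $P_M^\pm$ with random signs. Summing over $M>B$ and using \eqref{eq:low}, we arrive at
\[
R^{-1}\int_0^{T/2}\int_{|x|<R}|u|^2\dd x\dd t\lesssim B^{2(g-s)}\log^2(2B)+1+R^{1+2g}/B.
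\]
With $B\approx R^{1+s/g}$, the right-hand side is $O(R^{2g'})$, where $g'=g-\min(s,s^2)/(2g)$. So on the shorter strip $0<t<T/2$ we may replace $g$ by $g'$. After finitely many repetitions the exponent is below $4s$, and the previous case applies. This completes the proof of Theorem \ref{thm:unique}.

\subsection{Bounded potentials}
It remains to justify Remark \ref{rem:zero}. Let $V,W\in L^\infty$ and $g=(\gamma-1)/2<0$. The case $M\leq R$ of Lemma \ref{lem:duhamel} holds equally with $\vartheta(D/R)$ in place of $P_M$. Hence
\[
\|u\|_R\leq\|\vartheta(D/R)u\|_R+\sum_{M>R}\|P_Mu\|_R\lesssim T^{1/2}\sum_{M\geq R}\|u\|_M.
\]
The finite quantity $\sup_RR^{-g}\|u\|_R$ is thus at most $CT^{1/2}$ times itself, so it vanishes for small $T$.

\section{Unconditional uniqueness for nonlinear Schr\"odinger equations}\label{sec:NLS}

We finish with the proof of Theorem \ref{thm:NLS}. Let $u_1$ and $u_2$ be the two solutions. By the equation they are continuous in time with values in the tempered distributions, and it is in this sense that they take their initial data. The difference $u=u_1-u_2$ is then a null solution of $\LL u=Vu+W\bar u$, where
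\[
V=\int_0^1(\partial_z\mathcal N)(u_2+\theta u)\dd\theta,\qquad W=\int_0^1(\partial_{\bar z}\mathcal N)(u_2+\theta u)\dd\theta.
\]
For $s>0$, composition with a smooth function maps bounded subsets of $C^s_*$ to bounded subsets of $C^s_*$, see \cite[Chapter 13]{Tay}. So $V,W\in L^\infty((0,T);C^s_*)$. By a parabolic rescaling we may assume that $T=1$. Since $u$ is bounded, it belongs to $\mathcal G_n$, and $n<1+8s$ by hypothesis. Theorem \ref{thm:unique} gives $u_1=u_2$.

\end{document}
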